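\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\MM}{\mathcal M}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Aut}{Aut}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Normal forms for bounded domains]{Normal forms for bounded domains with real analytic boundary in $\C^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Convergent global normal forms are constructed for small real analytic perturbations of any bounded domain with real analytic boundary in $\C^N$, $N\ge 2$. No condition is imposed on the Levi form. The coefficients of the normal form are a complete and independent system of invariants under biholomorphisms normalized as in the Riemann mapping theorem. For a class of domains in $\C^2$ which realizes all models of finite type, the normal form is explicit.
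\end{abstract}
\maketitle

\section{Introduction}

Real hypersurfaces give rise to two classification problems, which were distinguished already by H.~Poincar\'e ([P]). The local problem concerns germs. It was solved in terms of normal forms by J.~Moser at Levi nondegenerate points ([CM]), and by M.~Kol\'a\v r at all points of finite type in $\C^2$ ([Ko1]; see [Ko2], [KZ] for the question of convergence). The global problem concerns bounded domains, and asks what should replace the Riemann mapping theorem.

The purpose of this paper is to construct normal forms for the global problem, near every bounded domain with real analytic boundary. The dimension is arbitrary. The boundary may be Levi degenerate and need not be pseudoconvex.

We begin by stating the problem. Let $\Om=\{\rho<0\}$ be such a domain in $\C^N$, $N\geq 2$, with $0\in\Om$. For a small real analytic function $\psi$ let $\Om_\psi=\{\rho+\psi<0\}$. Smallness is measured on a fixed complex neighbourhood of the boundary, which can be arbitrarily thin. Two domains are called equivalent if there is a biholomorphism $F$ between them with $F(0)=0$ and $F'(0)=I$. No boundary regularity of $F$ is assumed. The problem is to describe the equivalence classes of the domains $\Om_\psi$.

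The answer is given by Theorem 6.1. There is a sequence of real polynomials $e_1,e_2,\dots$ such that every $\Om_\psi$ is equivalent to a domain
\begin{equation}\label{intro}
\Big\{\rho+\sum_{k=1}^\infty c_k(\psi)\,e_k<0\Big\}.
\end{equation}
The series converges in a complex neighbourhood of the boundary, and the normalizing map is holomorphic across the boundary. Both depend real analytically on $\psi$. Two domains $\Om_\psi$, $\Om_{\psi'}$ are equivalent if and only if $c_k(\psi)=c_k(\psi')$ for all $k$. There are no relations among these invariants, since every small finite sum $\sum c_ke_k$ is its own normal form.

Earlier results on moduli of domains assume strict pseudoconvexity. Burns, Shnider and Wells ([BSW]) found infinite dimensional families of inequivalent domains, and Greene and Krantz ([GK]) studied biholomorphisms and automorphism groups under deformation. Lempert ([L]) and Bland and Duchamp ([BD]) obtained normal forms and moduli for pointed strongly convex domains by means of extremal discs. For strictly pseudoconvex CR structures in dimension three there are the normal form of Bland near the sphere ([B]) and the slice theorem of Cheng and Lee ([CL]). These constructions use extremal discs or the contact structure of the boundary, and neither tool is available for a general $\Om$. We know of no previous global normal form near a domain with Levi degenerate boundary.

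There are two difficulties. The first is that the linearized equation, viewed on the real boundary, loses derivatives. We measure the unknown vector field slightly outside $\Om$ instead. The Segre variety of an outside point passes through $\Om$, so the conjugate vector field enters the equation only as a compact term. Degenerate points are avoided by a choice of norms, in the spirit of Douady's privileged neighbourhoods ([D]).

The second difficulty is to show that equivalent domains have the same normal form. For this, equivalences must extend to a neighbourhood of $\overline\Om$ which does not depend on the perturbation. Extension of an individual map is known for pseudoconvex domains ([BR], [DF2]) and for $N=2$ ([DP1]), and the general case is the subject of the recent preprint [E]. We need a uniform statement for maps close to the identity, and prove it directly. The use of Segre varieties and contact elements follows Webster ([W1], [W2]) and Diederich and Pinchuk ([DP1]).

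The result is local in the space of domains, and the polynomials $e_k$ depend on $\Om$ and on the chosen neighbourhood. The series in \eqref{intro} converges on a smaller neighbourhood than $\psi$. For general $\Om$ we do not prove that all small series of this kind define pairwise inequivalent domains, only that those which arise as normal forms do. For the model domains of Section 5 the stronger statement is proved.

Section 2 contains notation and a lemma on the degeneracy set of the Segre family. In Section 3 we prove the uniform extension result (Proposition 3.5). Normal forms for general domains are defined and constructed in Section 4 (Definition 4.2, Proposition 4.3). Section 5 treats a class of domains in $\C^2$ whose boundaries realize all the models of [Ko1]. There the normal form is given by the vanishing of explicit Taylor coefficients (Definition 5.1, Theorem 5.2). In Section 6 we solve the equivalence problem (Theorem 6.1) and give applications, among them local triviality of families of mutually biholomorphic domains (Corollary 6.4).

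\section{Domains with real analytic boundary}

Let $\Om\subset\C^N$, $N\ge2$, be a bounded domain containing $0$, whose boundary $M$ is a smooth real analytic hypersurface. Let $\rho$ be a real analytic defining function near $M$, negative in $\Om$. By [DF1], a compact real analytic set contains no germ of a complex curve. This applies to $M$, so all its points are of finite type.

We denote by $d$ the signed distance to $M$, negative in $\Om$, and by $\hat z$ the point of $M$ nearest to $z$. Put
$$\Om^t=\{d<t\},\qquad W_r=\bigcup_{p\in M}B(p,r)\times B(p,r).$$
A function of a pair of points $(z,w)$ will be called holomorphic if it is holomorphic in $(z,\bar w)$, and polynomials are understood in the same sense. Such a function $Y$ is \emph{real} if $Y(z,\bar w)=\overline{Y(w,\bar z)}$. For a holomorphic map $F$ we write
$$Y\circ F=Y(F(z),\overline{F(w)}).$$

Let $\FF_r$ be the Banach space of bounded real holomorphic functions on $W_r$, with the supremum norm. Every real analytic real valued function near $M$ is the restriction to $w=z$ of an element of some $\FF_r$. We fix any $r>0$ so small that $\rho\in\FF_r$ and $\rho_{\bar w}\ne0$ on $W_r$. For small $\psi$, let $\Om_\psi$ be the domain bounded by the zero set of $(\rho+\psi)(z,\bar z)$ near $M$.

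\begin{definition}
A holomorphic map $F$ is \emph{normalized} if $F(0)=0$ and $F'(0)=I$. Two domains containing $0$ are \emph{equivalent} if there is a normalized biholomorphism between them.
\end{definition}

For bounded domains this biholomorphism is unique, by H.~Cartan's theorem. The next lemma is also classical.

\begin{lemma}\label{normal}
Let $\psi_j\to\psi$ and $\psi_j'\to\psi'$ be small elements of $\FF_r$. Let $F_j:\Om_{\psi_j}\to\Om_{\psi'_j}$ be biholomorphisms such that $F_j(0)$ stays in a compact subset of $\Om_{\psi'}$. Then a subsequence converges locally uniformly to a biholomorphism $\Om_\psi\to\Om_{\psi'}$. If $\psi=\psi'=0$ and the $F_j$ are normalized, then $F_j\to\id$.
\end{lemma}

\begin{proof}
Along a subsequence, $F_j\to F$ and $F_j^{-1}\to G$, and $G\circ F=\id$ near $0$. By Hurwitz's theorem the Jacobians of $F$ and $G$ have no zeros. Both maps are therefore open and take values in the open domains, so they are mutually inverse. The last statement follows from Cartan's theorem.
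\end{proof}

Let $\MM=\{(z,w):\rho(z,\bar w)=0\}$, and let $Q_z=\{w:(z,w)\in\MM\}$ be the Segre variety of $z$. A point $(z_0,w_0)\in\MM$ is called \emph{regular} if the covectors $\rho_z(z_0,\bar w)$ span $(\C^N)^*$ as $w$ runs through any neighbourhood of $w_0$ in $Q_{z_0}$.

Write a point near $M$ as $z=\hat z+t\nu$, where $\nu$ is the outer unit normal and $t=d(z)$. For $w=\hat z+\tau\nu$, the equation $\rho(z,\bar w)=0$ has a unique small solution $\tau=-t+O(t^2)$. We denote this point $w$ by $\kappa(z)$. The map $\kappa$ is continuous on a collar $\{|d|<\ep_0\}$, fixes $M$, and sends outside points into $\Om$. Put
$$\Sigma=\{z:\ |d(z)|<\ep_0,\ (z,\kappa(z))\text{ is not regular}\}.$$

\begin{lemma}\label{cross}
If $\ep_0$ is small, $\Sigma$ is a nowhere dense complex analytic subset of the collar. Every germ of a complex hypersurface at a point of $M$ which is contained in $\Sigma$ meets $\Om$.
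\end{lemma}

\begin{proof}
Let $n=N-1$ and $p\in M$. In normal coordinates $z=(z',z_N)$ centered at $p$ ([BER], Chapter IV) we have
$$\rho(z,\bar w)=E(z,\bar w)\big(\Theta(z,\bar w')-\bar w_N\big),\qquad \Theta(z,t)=\sum_\alpha\lambda_\alpha(z)t^\alpha,$$
where $E(0)\ne0$, $\lambda_0=z_N$ and $\lambda_\alpha(0)=0$. As $t$ runs through any open set, the covectors $d_z\Theta(z,t)$ span the same space as the $d\lambda_\alpha(z)$. Hence near $p$, $\Sigma$ is the analytic set on which the $d\lambda_\alpha$ have rank at most $n$.

Let $\lambda$ be a finite collection of the $\lambda_\alpha$ which includes $\lambda_0$ and generates the same ideal as all of them. By Krull's theorem, $\Theta$ lies in the ideal generated by $\lambda$ in $\C\{z,t\}$. It follows that
\begin{equation}\label{sign}
\rho(z,\bar z)=E(z,\bar z)\big(2i\im z_N+O(|z|\,|\lambda(z)|)\big).
\end{equation}
In particular $\{\lambda=0\}\subset M$. So $\lambda$ is a finite map, its generic rank is $N$, and $\Sigma$ is nowhere dense.

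Let $S\subset\Sigma$ be an irreducible hypersurface germ at $p$. The analytic germ $\lambda(S)$ has dimension $n$. Composing $\lambda$ with a linear map to $\C^n$ whose kernel meets the tangent cone of $\lambda(S)$ only at $0$, we obtain a map $\ell$ such that
$$|\lambda|\le C|\ell|\quad\text{on } S.$$
Then $\ell:S\to\C^n$ is a finite covering, unbranched outside a hypersurface. Let $U\subset\C^n$ be a ball whose closure misses the tangent cone of that hypersurface. The covering is unbranched over the points $ty$ with $y\in U$ and $t\ne0$ small. Hence, for some integer $m\geq1$, there is a holomorphic map $g(s,y)\in S$, defined for $y\in U$ and small $s\ne0$, with
$$\ell(g(s,y))=s^my.$$
The function $v=s^{-m}g_N$ is bounded, so it extends holomorphically to $s=0$.

At the point $g(s,y)$ the differential $d\ell$ has rank $n$, while all the $d\lambda_\alpha$ together have rank at most $n$. Thus $dz_N=b\cdot d\ell$ at this point, for some $b\in\C^n$. Evaluating on $\partial/\partial z_N$ gives $|b|\ge 1/C$. Pulling back by $g(s,\cdot)$ gives $d_yv=b$. Therefore $v(0,\cdot)$ is not constant, and we can fix $y$ with $v_0=v(0,y)\neq0$. Along the curve $s\mapsto g(s,y)$, formula \eqref{sign} becomes
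$$\rho=2iE(0)\im(v_0s^m)+o(|s|^m),$$
and this takes both signs.
\end{proof}

\section{Uniform extension of equivalences}

In this section $\psi_j,\psi_j'\to0$ in $\FF_r$. We write $\rho_j=\rho+\psi_j$ and $\rho_j'=\rho+\psi_j'$, and use the notation $\Om_j$, $M_j$, $\MM_j$ and $\Om'_j$, $M'_j$, $\MM'_j$ accordingly.

\begin{definition}
A sequence of maps $F=(F_j)$ is \emph{admissible} on an open set $U\subset\C^N$ if, on every relatively compact open subset, the $F_j$ are defined and holomorphic for large $j$ and converge uniformly to the identity. Two sequences are identified if on every such subset they agree for large $j$.

Let $(z_0,w_0)\in\MM$, and let $G$ and $F$ be admissible near $z_0$ and $w_0$, respectively. We call $G$ a \emph{reflection} of $F$ at $(z_0,w_0)$ if, on a neighbourhood of this point independent of $j$,
$$(z,w)\in\MM_j\ \Longrightarrow\ (G_j(z),F_j(w))\in\MM'_j\qquad\text{for large } j.$$
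\end{definition}

Admissible sequences form a sheaf and satisfy the identity theorem. Since $\rho_j$ and $\rho_j'$ are real, $G$ is a reflection of $F$ at $(z_0,w_0)$ exactly when $F$ is a reflection of $G$ at $(w_0,z_0)$. An extension of an admissible sequence will always mean an admissible extension.

\begin{lemma}\label{ext}
{\rm (a)} If admissible sequences are given on the two sides of $M$ near a point $q\in M$, at least one of them extends to a neighbourhood of $q$.

{\rm (b)} Let $S$ be a proper analytic subset of a domain $U$, and let $F$ be admissible on $U\setminus S$. If $F$ extends near some point of each irreducible component of $S$ of dimension $N-1$, then it extends to $U$.
\end{lemma}

\begin{proof}
If all holomorphic functions on an open set extend to a larger connected one, the extension preserves the supremum norm, and so preserves uniform convergence.

(a) We use Tr\'epreau's theorem [T]. As $M$ contains no complex hypersurface, for a small ball $U$ centered at $q$ there are a sign and a smaller concentric ball $U'$ such that all holomorphic functions on $U\cap\{\pm d>0\}$ extend to $U'$. Apply this to $F_j(z\pm\eta\nu)$, where $\nu$ is the outer normal at $q$ and $\eta>0$ is small compared with the radius of $U'$.

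(b) The set of smooth points of $S$ near which $F$ extends is open. It is also closed in the smooth part of $S$, because a limit point lies in the hull of a Hartogs figure which is relatively compact in the set where $F$ is already admissible. Hence $F$ extends outside an analytic set of codimension at least two. Such a set is removed by Hartogs figures in the same way.
\end{proof}

The next lemma is local. It uses only that $\rho_j,\rho_j'\to\rho$ uniformly and $\rho_{\bar w}\ne0$ near the given point.

\begin{lemma}\label{refl}
Let $(z_0,w_0)\in\MM$ be regular, and let $F$ be admissible near $w_0$. There are an admissible sequence $G$ near $z_0$ and a neighbourhood $\mathcal V$ of $(z_0,w_0)$ in $\MM$ with the following property. If $F$ has a reflection at some point of $\mathcal V$, then this reflection is the germ of $G$, and $G$ is a reflection of $F$ at every point of $\mathcal V$.
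\end{lemma}

\begin{proof}
Near $(z_0,w_0)$ we parametrize $\MM_j$ by $\bar w=\zeta_j(z,t)$, with $z$ in a ball $U$ around $z_0$ and $t$ in a ball $D\subset\C^{N-1}$. The $\zeta_j$ converge to a parametrization $\zeta$ of $\MM$. Put $\bar F_j(\bar w)=\overline{F_j(w)}$. If $U$ and $D$ are small, the holomorphic functions
$$E_j(y,z,t)=\rho_j'\big(y,\bar F_j(\zeta_j(z,t))\big)$$
converge uniformly on $U\times U\times D$ to $\rho(y,\zeta(z,t))$, which vanishes for $y=z$.

By regularity there are $t_1,\dots,t_N\in D$ for which the covectors $\rho_z(z_0,\zeta(z_0,t_i))$ are independent. The implicit function theorem gives balls $U_2\Subset U_1\Subset U$ around $z_0$ such that, for $z\in U_2$ and large $j$, the system
$$E_j(y,z,t_i)=0,\qquad i=1,\dots,N,$$
has a unique solution $y=G_j(z)$ in $U_1$. The sequence $G$ is admissible. Let $\mathcal V$ be the part of $\MM$ parametrized by $U_2\times D$.

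If $\tilde G$ is a reflection at a point of $\mathcal V$, then $E_j(\tilde G_j(z),z,t)=0$ for $(z,t)$ in an open set, and hence for all $t\in D$. So $\tilde G_j=G_j$ there. Then $E_j(G_j(z),z,t)$ vanishes on an open subset of $U_2\times D$, and therefore identically.
\end{proof}

Thus a reflection is unique at a regular point, and it continues along any connected set of regular points. It remains to find one reflection to start from.

\begin{lemma}\label{start}
Let $F_j:\Om_j\to\Om_j'$ be biholomorphisms which form an admissible sequence $F$ on $\Om$. Let $p\in M$ be a point at maximal distance from $0$. Then $F$ has a reflection at $(z_0,\kappa(z_0))$ for every $z_0\notin\overline\Om$ sufficiently close to $p$.
\end{lemma}

\begin{proof}
Let $J$ be the manifold of pairs $(w,L)$, where $L$ is a complex hyperplane in $T_w\C^N$. Let $J(\ep)$ be the part on which $|w-p|<\ep$ and the angle between $L$ and $T_p^cM$ is less than $\ep$. The hypersurface $M$ is strictly convex at $p$, so the map $(z,w)\mapsto(w,T_wQ_z)$ from $\MM$ to $J$ is a local diffeomorphism at $(p,p)$. Fix a small $\ep$. For large $j$, the corresponding maps for $\MM_j$ and $\MM'_j$ have inverses on $J(2\ep)$. Their $z$-components $\pi_j$ and $\pi_j'$ are antiholomorphic submersions with a common limit.

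Let $\tilde F_j$ be the lift of $F_j$ to $J$, and let $J_j$ be the open set of elements of $J(2\ep)$ over $\Om_j$ which $\tilde F_j$ maps into $J(2\ep)$. Consider on $J_j$ the condition
\begin{equation}\label{fib}
\pi_j'\circ\tilde F_j\ \text{ is locally constant on the fibers of }\pi_j.
\end{equation}
It is expressed by the vanishing of analytic functions. So if it holds on an open subset of a component of $J_j$, it holds on that component. We shall prove it near one boundary point and carry it to the point $x=\kappa(z_0)\in\Om$.

\emph{Step 1.} The pluriharmonic function $h(w)=\re\langle p-w,p\rangle$ satisfies $|w-p|^2\le2h(w)+o(1)$ on $\Om_j\cup\Om_j'$ as $j\to\infty$, and $h(x)>0$. For large $j$, let $C_j$ be the component containing $x$ of the set
$$\{w\in\Om_j:\ h(w)+h(F_j(w))<3h(x)\}.$$
On $C_j$ we have
\begin{equation}\label{near}
|w-p|^2+|F_j(w)-p|^2\le 7h(x).
\end{equation}
By the minimum principle, $C_j$ is not relatively compact in $\Om_j$. Hence some sequence in $C_j$ tends to a point $q_j\in M_j$, while its image tends to a point $q'_j\in M'_j$. If $x$ is close to $p$, both points are strictly pseudoconvex.

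By [FR], a biholomorphism of bounded domains which has a strictly pseudoconvex cluster value at a strictly pseudoconvex boundary point is continuous up to the boundary near that point. A continuous CR map between real analytic strictly pseudoconvex hypersurfaces extends holomorphically (see [DP2]). Applying this to $F_j$ and $F_j^{-1}$, we see that $F_j$ extends biholomorphically to some neighbourhood of $q_j$. It preserves Segre varieties there. Thus $\pi'_j\circ\tilde F_j=F_j\circ\pi_j$, and \eqref{fib} holds, near $(q_j,T^c_{q_j}M_j)$.

\emph{Step 2.} For $w\in\Om_j$ near $p$, let $\delta$ be its distance to $M_j$, and let $\nu$ be the outer normal at the nearest point of $M_j$. Define a Hermitian norm, with scalar product $\langle\,,\rangle_w$, by
$$\|v\|_w^2=\delta^{-1}|v|^2+\delta^{-2}|\langle v,\nu\rangle|^2 .$$
Define $\delta'$, $\nu'$ and $\|\cdot\|'$ in the same way for $\Om'_j$.

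On $\overline\Om$ we have $|z+p|^2\le4|p|^2-|z-p|^2$, so $|z+p|^2$ has a unique and nondegenerate maximum on $M$, at $p$. This property is stable under small $C^2$ perturbations. Hence, for large $j$, the ball of radius $2|p|$ tangent to $M_j$ at any point near $p$ contains $\Om_j$. There are also inner tangent balls of a fixed radius. Comparison with these two balls shows that the Kobayashi metric of $\Om_j$ is equivalent to $\|\cdot\|_w$ near $p$, uniformly in $j$. The same is true for $\Om_j'$. Consequently
\begin{equation}\label{kob}
C^{-1}\|v\|_w\le\|dF_j(w)v\|'_{F_j(w)}\le C\|v\|_w,\qquad w\in C_j,
\end{equation}
with $C$ independent of $j$ and $x$.

\emph{Step 3.} For $w\in C_j$, let $v_1$ and $v_2$ be the vectors $\nu$ and $dF_j(w)^{-1}\nu'$, scaled to unit length in $\|\cdot\|_w$. Here $\nu'$ is taken at $F_j(w)$. The set
$$\Gamma_j=\{(w,\theta)\in C_j\times S^1:\ \re(\bar\theta\langle v_1,v_2\rangle_w)>-\tfrac12\}$$
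is open, and its fibers over $C_j$ are nonempty and connected. So it is connected. For $(w,\theta)\in\Gamma_j$ put
$$\xi(v)=\langle v,v_1+\theta v_2\rangle_w,\qquad L=\ker\xi .$$
Then $|\xi(v)|\le2\|v\|_w$, while $|\xi(v_1)|>\frac12$ and $|\xi(v_2)|>\frac12$. Thus $|\xi(\nu)|\ge(2\delta)^{-1}$, and $|\xi(v)|\le2\delta^{-1/2}|v|$ for $v\perp\nu$. The angle between $L$ and $\nu^\perp$ is therefore $O(\sqrt\delta)$. By \eqref{kob}, the angle between $dF_j(w)L$ and $\nu'^{\perp}$ is likewise $O(\sqrt{\delta'})$.

If $x$ is close enough to $p$, it follows from \eqref{near} that $(w,\theta)\mapsto(w,L)$ maps $\Gamma_j$ continuously into $J_j\cap J(\ep)$. The image accumulates at $(q_j,T^c_{q_j}M_j)$ and contains an element over $x$. By Step 1, \eqref{fib} holds near this element.

Let $U\Subset\Om$ be a small fixed ball around $x$. The part of $J(\ep)$ over $U$ is connected, and $\tilde F_j\to\id$ uniformly on it. For large $j$ it lies in $J_j$, so \eqref{fib} holds on all of it. In particular, on a fixed neighbourhood of $(x,T_xQ_{z_0})$ we have $\pi'_j\circ\tilde F_j=G_j\circ\pi_j$, where $G_j$ is holomorphic near $z_0$ and $G_j\to\id$. By the definition of $\pi_j$ and $\pi'_j$, the sequence $G$ is a reflection of $F$ at $(z_0,x)$.
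\end{proof}

\begin{proposition}\label{unif}
Let $F_j:\Om_j\to\Om'_j$ be biholomorphisms converging to the identity locally uniformly in $\Om$. Then there is $t>0$ such that for large $j$ the map $F_j$ extends holomorphically to $\Om^t$, and
$$\rho'_j\circ F_j=u_j\rho_j$$
with $u_j$ holomorphic on $W_t$. Moreover, $F_j\to\id$ and $u_j\to1$ uniformly on these sets.
\end{proposition}

\begin{proof}
Suppose first that $F$ extends to a neighbourhood of a point $q\in M$. For large $j$ the extension maps $M_j$ into $M_j'$. In a small fixed polydisc around $(q,q)$, the set $\MM_j$ is a connected graph, and the diagonal of $M_j$ is maximally totally real in it. So $\rho'_j\circ F_j$ vanishes on $\MM_j$, which means that $F$ is its own reflection near $(q,q)$. The quotient $u_j$ is holomorphic there. It tends to $1$ off $\MM$, and by the maximum principle also near $(q,q)$. It is therefore enough to extend $F$ near each point of $M$.

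Let $M^0$ be the component of $M$ containing the point $p$ of Lemma \ref{start}. Every other component bounds a hole of $\Om$, and $F$ extends across it by Hartogs' theorem. Let $C$ be the outer half of the collar of $M^0$, with $\Sigma$ removed. It is connected. By Lemmas \ref{refl} and \ref{start}, there is an admissible sequence $G$ on $C$ which is a reflection of $F$ at all points $(z,\kappa(z))$, $z\in C$.

Let $q\in M^0\setminus\Sigma$. By Lemma \ref{ext}(a), $F$ or $G$ extends to a neighbourhood of $q$. If $G$ does, we apply Lemma \ref{refl} to $G$ at the regular point $(q,q)$. Since $F$ is a reflection of $G$ at the nearby points $(\kappa(z),z)$, it extends as well. So $F$ extends in both cases. Being its own reflection, the extension agrees with $G$ on the outer side, by the uniqueness in Lemma \ref{refl}.

Now let $q\in M^0\cap\Sigma$. Choose a connected neighbourhood $U$ of $q$ in the collar such that all irreducible components of $\Sigma\cap U$ pass through $q$. We have shown that $F$ is admissible on $(U\setminus\Sigma)\cup\Om$. By Lemma \ref{cross}, each component of dimension $N-1$ meets $\Om$. By Lemma \ref{ext}(b), $F$ extends to $U$.
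\end{proof}

\begin{corollary}\label{r1}
There is $r_1\in(0,r/3)$, depending only on $\rho$ and $r$, with the following property. If $\psi,\psi'\in\FF_r$ are small and $F:\Om_\psi\to\Om_{\psi'}$ is a normalized biholomorphism, then $F$ extends to $\Om^{2r_1}$, and
$$(\rho+\psi')\circ F=u\,(\rho+\psi)$$
with $u$ real and holomorphic on $W_{2r_1}$. The suprema of $|F-\id|$ and $|u-1|$ on these sets tend to zero with $\|\psi\|+\|\psi'\|$.
\end{corollary}

\begin{proof}
For some $t>0$, whenever $\|\psi\|+\|\psi'\|<t$, both $F-\id$ and $u-1$ are holomorphic and bounded by $1$ on $\Om^t$ and $W_t$, respectively. Otherwise a sequence of counterexamples with $t=1/j$ would contradict Lemma \ref{normal} and Proposition \ref{unif}. Take $3r_1<\min(t,r)$. The last statement follows from Proposition \ref{unif} and Vitali's theorem.
\end{proof}

\section{Normal forms for general domains}

We look for a normalized map $H=\id+X$ and a real function $a$ such that
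\begin{equation}\label{main}
(1+a)\cdot(\rho+\psi)\circ H=\rho+\phi,
\end{equation}
with $\phi$ in a prescribed linear space. The linearization in $(X,a)$ is
\begin{equation}\label{lin}
\LL(X,a)=\rho_z(z,\bar w)X(z)+\rho_{\bar w}(z,\bar w)\overline{X(w)}+a(z,\bar w)\rho(z,\bar w).
\end{equation}
We construct algebras $A$ and $B$, for $X$ and $a$, on which $\LL$ has closed range.

Fix $s=2N+1$. On a bounded domain in $\C^N$ or $\C^{2N}$ satisfying the cone condition, the Sobolev space $H^s$ consists of bounded functions, and multiplication in it is continuous ([AF], Chapter 4).

Let $r_1$ be given by Corollary \ref{r1}. In the coordinates $(z,\bar w)$, the diagonal of $M$ is a compact subset of a totally real linear subspace, so it is polynomially convex. By the Oka--Weil theorem there is $r_2<r_1/2$ such that every holomorphic function on $W_{r_1}$ is a uniform limit of polynomials on $W_{2r_2}$. Fix $\ep>0$ small compared with $r_2$ and $\ep_0$.

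\smallskip
\emph{The algebra $A$.} The set $G_\infty=\Om^\ep\cup(\Om^{3\ep}\setminus\Sigma)$ is open and connected. Every point of $\overline{\Om^{2\ep}}$ is the center of a small linear disc in $\Om^{3\ep}$ with boundary in $G_\infty$. By compactness, all the boundaries can be taken in one compact set $K\subset G_\infty$. Choose a smoothly bounded domain $G$ with
$$K\cup\overline\Om\subset G\Subset G_\infty .$$
Let $A$ be the closure of $\mathcal O(\Om^{r_1})$ in $H^s(G)$. By the maximum principle, the elements of $A$ extend to $\Om^{2\ep}$, with $\sup_{\Om^{2\ep}}|f|\le C\|f\|_A$. Hence
\begin{equation}\label{compact}
\text{the restriction map } A\to C(\overline{\Om^\ep})\text{ is compact.}
\end{equation}

\emph{The algebra $B$.} Let $z_0\in\overline G\setminus\Om^\ep$. Then $(z_0,\kappa(z_0))$ is regular and $\kappa(z_0)\in\Om$. In suitable affine coordinates $\bar w=(t,\tau)\in\C^{N-1}\times\C$, centered at $\overline{\kappa(z_0)}$, the set $\MM$ is locally a graph $\tau=\Theta(z,t)$. Choose a small $\eta>0$, a ball $D$ around $t=0$, points $t_1,\dots,t_N\in D$ and a ball $U$ around $z_0$, so that the following hold.
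\begin{itemize}
\item[(i)] The points $w$ with $t\in\overline D$ and $|\tau|\le2\eta$ lie in $\Om$. For these $w$ and for $z\in\overline U$, the zeros of $\rho$ are given by $\tau=\Theta(z,t)$, and $|\Theta|<\eta/2$.
\item[(ii)] The covectors $\rho_z(z,t_i,\Theta(z,t_i))$, $i=1,\dots,N$, are independent for all $z\in\overline U$.
\item[(iii)] $U$ is disjoint from $\overline\Om$, and $G\cap U$ is a domain satisfying the cone condition.
\end{itemize}
We cover $\overline G\setminus\Om^\ep$ by finitely many such balls $U$, and associate to each of them the domain
\begin{equation}\label{box}
\{(z,w):\ z\in G\cap U,\ t\in D,\ \eta<|\tau|<2\eta\}.
\end{equation}
Its closure is disjoint from $\MM$.

Let $\mathcal W$ be the union of those components of $W_{r_2}\cap(G\times G)$ which meet the diagonal of $M$. It contains the domains \eqref{box}. Indeed, given a point $(z,w)$ of one of them, we first move $w$ to $\hat z$ by a path of length $O(\ep)$ in $\overline\Om$. Then we move $z$ inside $G$ until it first meets $M$, keeping $w=\hat z$.

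Choose $r_3>0$ with $\overline{W_{r_3}}\subset\mathcal W$. We add to the domains \eqref{box} finitely many balls with closures in $\mathcal W\setminus\MM$, of two kinds. The balls of the first kind are chosen so that each point of $\overline{W_{r_3}}$ is the center of an analytic disc with boundary in their union. The balls of the second kind form chains joining each of the preceding domains to $W_{r_3}$. This is possible since $\MM$ does not disconnect the components of $\mathcal W$. Finally, we add the images of all these domains under $(z,w)\mapsto(w,z)$.

Let $\{\mathcal G_i\}$ be the resulting finite family, and let $B$ be the completion of the polynomials in the norm
$$\|Y\|_B^2=\sum_i\|Y\|^2_{H^s(\mathcal G_i)}.$$
It is a separable Hilbert space with continuous multiplication. Its real elements form a real Hilbert space $B_\R$, in which real polynomials are dense. The construction gives the following properties.
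\begin{itemize}
\item[(B1)] Restriction is a bounded injective map $B_\R\to\FF_{r_3}$. Boundedness comes from the balls of the first kind, injectivity from those of the second.
\item[(B2)] Holomorphic functions on $W_{r_1}$ belong to $B$, and $\|Y\|_B\le C\sup_{W_{r_1}}|Y|$.
\item[(B3)] The maps $f\mapsto f(z)$ and $f\mapsto\overline{f(w)}$ are bounded from $A$ to $B$, since $\mathcal G_i\subset G\times G$.
\item[(B4)] $\|a\|_B\le C\|a\rho\|_B$, since $\rho$ has no zeros on $\overline{\mathcal G_i}$.
\end{itemize}

Let $\mathcal X$ be the space of all $X\in A^N$ with $X(0)=0$ and $X'(0)=0$.

\begin{lemma}\label{closed}
The operator $\LL:\mathcal X\times B_\R\to B_\R$ is bounded and injective. Its range $\mathcal R$ is closed and has infinite codimension.
\end{lemma}

\begin{proof}
Boundedness follows from (B2) and (B3). We claim that for $Y=\LL(X,a)$
\begin{equation}\label{est}
\|X\|_A+\|a\|_B\le C\Big(\|Y\|_B+\sup_{\Om^\ep}|X|\Big).
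\end{equation}
By density we may assume that $X\in\mathcal O(\Om^{r_1})^N$ and that $a$ is a polynomial.

Consider one of the domains \eqref{box}. The map $(t,\tau)\mapsto Y(\cdot,t,\tau)\in H^s(G\cap U)$ is holomorphic, and its $L^2$ norm over $D\times\{\eta<|\tau|<2\eta\}$ is at most $C\|Y\|_B$. By the mean value inequality, its values on compact subsets are bounded by $C\|Y\|_B$. Put $\zeta_i(z)=(t_i,\Theta(z,t_i))$. The formula
$$Y(z,\zeta_i(z))=\frac1{2\pi\sqrt{-1}}\int_{|\tau|=3\eta/2}\frac{Y(z,t_i,\tau)}{\tau-\Theta(z,t_i)}\,d\tau$$
shows that the norm of $Y(z,\zeta_i(z))$ in $H^s(G\cap U)$ is at most $C\|Y\|_B$.

Substituting $\bar w=\zeta_i(z)$ into \eqref{lin} removes the term $a\rho$ and gives
$$\rho_z(z,\zeta_i(z))X(z)=Y(z,\zeta_i(z))-\rho_{\bar w}(z,\zeta_i(z))\bar X(\zeta_i(z)),\qquad i=1,\dots,N.$$
By (i), the last term involves $X$ only on a compact subset of $\Om$. So its $H^s$ norm is at most $C\sup_\Om|X|$. By (ii) we can solve this system for $X(z)$, and the norm of $X$ in $H^s(G\cap U)$ is bounded by the right side of \eqref{est}. The part of $\overline G$ not covered by the balls $U$ is a compact subset of $\Om^\ep$, where Cauchy's estimates apply. This bounds $\|X\|_A$. Then \eqref{lin}, (B3) and (B4) bound $\|a\|_B$, which proves \eqref{est}.

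By \eqref{compact} and \eqref{est}, $\LL$ has closed range. Suppose $\LL(X,a)=0$. Then the real part of the vector field $X$ is tangent to $M$, so its flow consists of normalized automorphisms of $\Om$. Hence $X=0$ by Cartan's theorem, and $a=0$ by (B4).

Finally, consider the $m$-jets at a point of $M$ of the restrictions to $M$. The elements of $B_\R$ give a space of dimension $\binom{m+2N-1}{m}$, and those of $\mathcal R$ a space of dimension at most $2N\binom{m+N}{m}$. Since $N\ge2$, the difference is unbounded.
\end{proof}

Let $\tilde e_1,\tilde e_2,\dots$ be an orthonormal basis of $\mathcal R^\perp$. Choose real polynomials $e_k$ with $\sum\|e_k-\tilde e_k\|_B^2<\frac14$. The operator which is the identity on $\mathcal R$ and sends $\tilde e_k$ to $e_k$ differs from the identity by less than $\frac12$ in norm, so it is invertible. Hence
\begin{equation}\label{split}
B_\R=\mathcal R\oplus\mathcal N,\qquad \mathcal N=\Big\{\sum c_ke_k:\ c=(c_k)\in\ell^2(\R)\Big\},
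\end{equation}
and $c\mapsto\sum c_ke_k$ is an isomorphism of $\ell^2(\R)$ onto $\mathcal N$.

\begin{definition}
The defining function $\rho+\phi$ is in \emph{normal form} if $\phi\in\mathcal N$.
\end{definition}

\begin{proposition}\label{ift}
There are $\delta>0$ and a neighbourhood $\mathcal U$ of zero in $\mathcal X\times B_\R\times\mathcal N$ such that for every $\psi\in\FF_r$ with $\|\psi\|<\delta$, equation \eqref{main} has exactly one solution $(X,a,\phi)\in\mathcal U$. The solution is a real analytic function of $\psi$, and $H=\id+X$ maps $\Om_\phi$ biholomorphically onto $\Om_\psi$.
\end{proposition}

\begin{proof}
For a bounded holomorphic function $\chi$ on $W_{2r_1}$ and small $X$ we have
\begin{equation}\label{taylor}
\chi\circ(\id+X)=\sum_{\alpha,\beta}\frac{\partial_z^\alpha\partial_{\bar w}^\beta\chi}{\alpha!\,\beta!}\,X(z)^\alpha\,\overline{X(w)}^{\,\beta}.
\end{equation}
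By Cauchy's estimates and (B2), the coefficients have norm in $B$ at most $C^{1+|\alpha|+|\beta|}\sup|\chi|$. By (B3), the series converges in $B$ and defines a real analytic function of $(\chi,X)$. So the difference of the two sides of \eqref{main} is a real analytic map with values in $B_\R$. Its derivative in $(X,a,\phi)$ at the origin is $\LL(X,a)-\phi$. This is an isomorphism by Lemma \ref{closed} and \eqref{split}, and the implicit function theorem applies.

For small $\psi$, the map $H$ is $C^1$ close to the identity on $\overline{\Om^\ep}$, hence injective there. By (B1), $a$ and $\phi$ are small in $\FF_{r_3}$. Restricting \eqref{main} to $w=z$, we get $H(\Om_\phi)=\Om_\psi$.
\end{proof}

\section{Normal forms for model domains}

In this section $N=2$ and
\begin{equation}\label{model}
\rho=|z_2|^2+P(z_1,\bar z_1)-1,\qquad P=|z_1|^{2l}+\sum_{1\le i,j<l}p_{ij}z_1^i\bar z_1^j,
\end{equation}
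where $l\ge1$ and $p_{ij}=\overline{p_{ji}}$. We assume that $\Om=\{\rho<0\}$ is connected and that $1$ is not a critical value of $P(z_1,\bar w_1)$ on $\C^2$. Then $\MM$ is a smooth hypersurface in $\C^4$.

This class contains the ball and the Thullen domains $|z_2|^2+|z_1|^{2l}<1$. It also realizes every model of [Ko1]. Let $P_k\neq0$ be a real homogeneous polynomial of degree $k$ without harmonic terms. Take $P=t(\ep P_k+|z_1|^{2k})$, with $\ep>0$ small and $t$ generic near $1$, and rescale $z_1$. Then the points $(0,e^{i\theta})$ are of type $k$, and their model is given by a positive multiple of $P_k$.

\begin{definition}
The defining function $\rho+\phi$ is in \emph{normal form} if $\phi$ is real and
$$\phi=\sum_{i,j}a_{ij0}\,z_1^i\bar z_1^j+2\re\sum_{m\ge1}\sum_{i,j}a_{ijm}\,z_1^i\bar z_1^jz_2^m,$$
where, for $i,m\ge0$,
\begin{equation}\label{cond}
\begin{aligned}
a_{i,0,m}&=0, && i+m\ge1,\\
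a_{l-1+i,\,l,\,m}&=0, && i+m\ge2,\\
a_{0,i,1}&=0, && i\ge2.
\end{aligned}
\end{equation}
\end{definition}

For $R=(R_1,R_2)$, let $\Delta_R$ be the polydisc of polyradius $R$. Let $\mathcal E_R$ be the Banach algebra of power series with finite norm
$$\Big\|\sum y_{\alpha\beta}z^\alpha\bar w^\beta\Big\|_R=\sum|y_{\alpha\beta}|R^{\alpha+\beta}.$$
We call $R$ \emph{large} if $\overline\Om\subset\Delta_R$ and $R_2^2>1+\|P\|_R$. This is an open condition. Inequalities between polyradii are meant componentwise.

\begin{theorem}\label{explicit}
Let $R'<R$ be large. For every real $\psi$ with $\|\psi\|_R$ small, $\Om_\psi$ is equivalent to a domain $\Om_\phi$ in normal form, where $\phi\in\mathcal E_{R'}$ depends real analytically on $\psi$ and vanishes for $\psi=0$. Distinct normal forms in a neighbourhood of zero in $\mathcal E_{R'}$ define inequivalent domains.
\end{theorem}

\begin{proof}
We first study the linearized equation in $\mathcal E_R$, for any large $R$. Call a series \emph{reduced} if none of its monomials is divisible by $z_2\bar w_2$. The map $(a,Y_0)\mapsto az_2\bar w_2+Y_0$, with $Y_0$ reduced, is an isometry onto $\mathcal E_R$ for the norm $R_2^2\|a\|_R+\|Y_0\|_R$. Since $\|1-P\|_R<R_2^2$, the map $(a,Y_0)\mapsto a\rho+Y_0$ is an isomorphism too.

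Write a vector field with $X(0)=0$, $X'(0)=0$ as
$$X=\big(f(z),\ g(z_1)+z_2h(z)\big),$$
where $f$ and $g$ vanish to second order and $h(0)=0$. Modulo $\rho$, the function $\LL(X,0)$ is the sum of the reduced series
$$S=P_{z_1}f+(1-P)h+\bar w_2\,g$$
and its conjugate $S^*(z,\bar w)=\overline{S(w,\bar z)}$. For a real series, conditions \eqref{cond} prescribe the coefficients of the monomials
$$z_1^iz_2^m\ \ (i+m\ge1),\qquad z_1^{l-1+i}z_2^m\bar w_1^l\ \ (i+m\ge2),\qquad z_1^i\bar w_2\ \ (i\ge2).$$
None of them occurs in $S^*$. Indeed, $S^*$ vanishes for $w=0$, it has degree at most $l$ in $z$, and its part linear in $\bar w$ does not depend on $z$. The parts of $S$ of these three kinds are
$$h,\qquad z_1^{l-1}\bar w_1^l\,(lf-z_1h),\qquad \bar w_2\,g .$$
They can be prescribed arbitrarily, and they determine $h$, $f$ and $g$ with bounds in the norm $\|\cdot\|_R$. Hence $(X,a,\phi)\mapsto\LL(X,a)-\phi$, with $a$ real and $\phi$ in normal form, is an isomorphism onto the real part of $\mathcal E_R$.

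For $\psi\in\mathcal E_R$, and unknowns small in the norm $\|\cdot\|_{R'}$, both sides of \eqref{main} are real analytic with values in $\mathcal E_{R'}$. The implicit function theorem gives a locally unique solution. This proves the first statement.

If the second statement fails, there are normal forms $\phi_j\ne\phi_j'$ tending to zero in $\mathcal E_{R'}$, and normalized biholomorphisms $F_j:\Om_{\phi_j}\to\Om_{\phi_j'}$. By Lemma \ref{normal} and Proposition \ref{unif}, $F$ is admissible on a neighbourhood $V$ of $\overline\Om$, and it is its own reflection along the diagonal of $M$. We show that it extends to $\Delta_{R'}$.

For small $\ep$, and $z$ in the connected set
$$C=\{0<|z_1|<R_1',\ \ 1-\ep<|z_2|<R_2'\},$$
the point $w=(0,1/\bar z_2)$ lies in $V\cap Q_z$. The pair $(z,w)$ is regular. Indeed, $\rho_z=(P_{z_1},\bar w_2)$, and $P_{z_1}(z_1,\cdot)$ is a nonzero polynomial vanishing at the origin. Starting near $z=w=(0,1)$, Lemma \ref{refl} gives an admissible sequence on $C$. By the identity theorem it agrees with $F$ near the circle $\{z_1=0,\ |z_2|=1\}$. Laurent expansion in $z_1$ extends it across $z_1=0$. Since $F$ is admissible near the disc $\{z_1=0,\ |z_2|\le1\}$, Laurent expansion in $z_2$ then extends it to $\Delta_{R'}$.

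The manifold $\MM\cap(\Delta_{R'}\times\Delta_{R'})$ is connected, because its projection to $(z_1,w_1)$ has a continuous section and connected fibers $\{z_2\bar w_2=1-P\}$. Near each of its points, $\MM_j$ is a connected graph over a fixed ball. So the set of points at which $F$ is its own reflection is open and closed, and is therefore the whole manifold. As in Proposition \ref{unif},
$$(\rho+\phi_j')\circ F_j=u_j(\rho+\phi_j),$$
where $u_j\to1$ on compact subsets of $\Delta_{R'}\times\Delta_{R'}$.

Fix a large $R''<R'$. Both $(F_j-\id,\ u_j^{-1}-1,\ \phi_j)$ and $(0,0,\phi_j')$ solve \eqref{main} with $\psi=\phi_j'$, and both tend to zero in $\|\cdot\|_{R''}$. Local uniqueness for the pair $R''<R'$ gives $\phi_j=\phi'_j$ for large $j$, a contradiction.
\end{proof}

\section{The equivalence problem and applications}

We return to a general domain. For small $\psi\in\FF_r$, write the function $\phi$ of Proposition \ref{ift} as $\sum c_k(\psi)e_k$, and denote the map $H$ by $H_\psi$.

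\begin{theorem}\label{thm}
Let $\Om\subset\C^N$, $N\ge2$, be a bounded domain with smooth real analytic boundary, containing $0$, and let $r>0$ be small. There are real polynomials $e_1,e_2,\dots$, numbers $\delta,r_3>0$, and a real analytic map
$$c:\{\psi\in\FF_r:\ \|\psi\|<\delta\}\to\ell^2(\R)$$
with the following properties. The series $\sum b_ke_k$ converges in $\FF_{r_3}$ for all $b\in\ell^2(\R)$, and for $\|\psi\|,\|\psi'\|<\delta$:

{\rm(a)} $\Om_\psi$ is equivalent to the domain $\{\rho+\sum c_k(\psi)e_k<0\}$. The equivalence $H_\psi$ from this domain to $\Om_\psi$ is holomorphic on a fixed neighbourhood of $\overline\Om$ and real analytic in $\psi$.

{\rm(b)} $\Om_\psi$ and $\Om_{\psi'}$ are equivalent if and only if $c(\psi)=c(\psi')$.

{\rm(c)} If $\psi=\sum b_ke_k$ near $M$, with $b\in\ell^2(\R)$, then $c(\psi)=b$. In particular, for every $m$, all sufficiently small sequences $(b_1,\dots,b_m,0,\dots)$ are values of $c$.
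\end{theorem}

\begin{proof}
The convergence statement follows from (B1), and (a) is Proposition \ref{ift}. In (c), the equality $\psi=\sum b_ke_k$ holds in $B$, by (B1) and (B2). So $(0,0,\psi)$ solves \eqref{main}, and it lies in $\mathcal U$ if $\delta$ is small.

If $c(\psi)=c(\psi')$, then $H_{\psi'}\circ H_\psi^{-1}$ is an equivalence. Conversely, let $F:\Om_\psi\to\Om_{\psi'}$ be a normalized biholomorphism, and let $u$ be given by Corollary \ref{r1}. Let $(X,a,\phi)$ be the solution of \eqref{main} for $\psi$, with $H=\id+X$. Define
$$\id+X'=F\circ H,\qquad 1+a'=\frac{1+a}{u\circ H}.$$
The functions $F-\id$ and $u-1$ are holomorphic and small on $\Om^{2r_1}$ and $W_{2r_1}$. By \eqref{taylor} and the analogous expansion in $A$, we have $X'\in\mathcal X$ and $a'\in B_\R$, and both tend to zero with $\|\psi\|+\|\psi'\|$. Moreover,
$$(1+a')\cdot(\rho+\psi')\circ F\circ H=(1+a)\cdot(\rho+\psi)\circ H=\rho+\phi .$$
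After decreasing $\delta$, the triple $(X',a',\phi)$ lies in $\mathcal U$. It is then the solution of \eqref{main} for $\psi'$, and $c(\psi')=c(\psi)$.
\end{proof}

\begin{corollary}
Let $\psi_t\in\FF_r$ depend real analytically on $t\in\R^m$, with $\psi_0=0$. There is an integer $k_0$ such that for small $t$ and $t'$, the domains $\Om_{\psi_t}$ and $\Om_{\psi_{t'}}$ are equivalent if and only if $c_k(\psi_t)=c_k(\psi_{t'})$ for $k\le k_0$.
\end{corollary}

\begin{proof}
The functions $c_k(\psi_t)-c_k(\psi_{t'})$ extend holomorphically to a common neighbourhood of $0$ in $\C^{2m}$. Near $0$, finitely many of them define their common zero set.
\end{proof}

Dropping the normalization at $0$ adds only finitely many parameters, as long as the image of $0$ stays away from the boundary. For a complex affine map $T$ close to the identity, put $\psi\cdot T=(\rho+\psi)\circ T-\rho$. This is an element of $\FF_{r/2}$, real analytic in $(\psi,T)$, and $\Om_{\psi\cdot T}=T^{-1}(\Om_\psi)$.

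For the next corollary only, we assume that the automorphisms of $\Om$ extend holomorphically across $M$. This holds if $\Om$ is pseudoconvex ([BR], [DF2]), if $N=2$ ([DP1]), and according to [E] in general. For $g\in\Aut(\Om)$ write $\rho\circ g=u_g\rho$ and put $\psi^g=(\psi\circ g)/u_g$. Then $\Om_{\psi^g}=g^{-1}(\Om_\psi)$.

Let $K\subset\Om$ be compact. By Lemma \ref{normal}, the set $\Gamma$ of automorphisms with $g(0)\in K$ is compact. Proposition \ref{unif}, applied to $g^{-1}\circ g_j$ when $g_j\to g$, shows that the maps $\psi\mapsto\psi^g$, $g\in\Gamma$, are uniformly bounded from $\FF_r$ to some $\FF_{2r'}$. Let $c$ be the map of Theorem \ref{thm} for the radius $r'$, and fix a sufficiently small neighbourhood $O$ of the identity in the affine group.

\begin{corollary}
Let $\psi,\psi'\in\FF_r$ be small. If there is a biholomorphism $F:\Om_{\psi'}\to\Om_\psi$ with $F(0)\in K$, then
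$$c(\psi')=c(\psi^g\cdot T)\qquad\text{for some } g\in\Gamma,\ T\in O.$$
Conversely, this equality implies that $\Om_\psi$ and $\Om_{\psi'}$ are biholomorphic.
\end{corollary}

\begin{proof}
The converse follows from Theorem \ref{thm}(b). Suppose the first statement fails for maps $F_j$, with $\psi_j,\psi_j'\to0$. By Lemma \ref{normal} we may assume $F_j\to g\in\Gamma$. The affine part $T_j$ of $g^{-1}\circ F_j$ at $0$ tends to the identity, and $T_j^{-1}\circ g^{-1}\circ F_j$ is normalized. Theorem \ref{thm}(b) gives the equality for large $j$, a contradiction.
\end{proof}

The last application is an analogue for bounded domains of the theorem of Fischer and Grauert on compact complex manifolds ([FG]). Related questions for strictly pseudoconvex domains are studied in [GGZ]. Here no normalization is involved, and $\Aut(\Om)$ is arbitrary.

\begin{corollary}
Let $\psi_t\in\FF_r$ depend real analytically on $t\in\R^m$, with $\psi_0=0$. Suppose that $\Om_{\psi_t}$ is biholomorphic to $\Om$ for all small $t$. Then for small $t$ there are biholomorphisms $\Om\to\Om_{\psi_t}$ which are holomorphic on a fixed neighbourhood of $\overline\Om$ and real analytic in $t$.
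\end{corollary}

\begin{proof}
We use Theorem \ref{thm} with radius $r/2$, and put $\Phi(t,T)=c(\psi_t\cdot T)$. Let $q$ be the real dimension of the affine group minus that of the Lie group $\Aut(\Om)$.

The kernel of $d_T\Phi(0,\id)$ consists of the affine vector fields $Z$ with $\LL(Z,0)\in\mathcal R$. For such $Z$ there is $X\in\mathcal X$ such that the real part of $Z-X$ is tangent to $M$. Then $Z-X$ lies in the Lie algebra of $\Aut(\Om)$, and its $1$-jet at $0$ is $Z$. Hence $d_T\Phi$ has rank at least $q$ near $(0,\id)$.

We claim that $\Phi$ has rank at most $q$ everywhere. The group $\Aut(\Om)$ acts freely and properly on the holomorphic frame bundle of $\Om$, and the quotient is a manifold of dimension $q$. Let $\sigma(t,T)$ be the class in this quotient of the $1$-jet of $F\circ T$ at $0$, where $F:\Om_{\psi_t}\to\Om$ is any biholomorphism. By Lemma \ref{normal}, $\sigma$ has closed graph. By Theorem \ref{thm}(b), the value of $\sigma$ determines that of $\Phi$.

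If the rank of $\Phi$ exceeded $q$ somewhere, then $\Phi$, and with it $\sigma$, would be injective on a closed ball of dimension $q+1$. By Baire's theorem, $\sigma$ would map a smaller ball into a compact set, and so would be continuous on it. This contradicts invariance of domain.

So $\Phi$ has constant rank, equal to the rank of $d_T\Phi$. By the rank theorem there is a real analytic map $T(t)$ with $T(0)=\id$ and $\Phi(t,T(t))=0$. The maps $T(t)\circ H_{\psi_t\cdot T(t)}$ have the required properties.
\end{proof}

\end{document}
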